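# Optimal self-correcting quantum memory from stacks of planar codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study planar codes with open boundaries that are stacked and coupled by local terms of fixed strength. A single planar code with all-to-all anyon interactions was found to have a lifetime exponential in its area [arXiv:1206.0991], but only with an unbounded energy per qubit and up to a maximal size. Local three-dimensional memories have since been found. The best of them misses the upper bounds on log-lifetime, capacity and distance by polylogarithmic factors [arXiv:2612.02133]. We remove these factors. For every $D\ge3$ we construct a local stabilizer Hamiltonian in a box of side $L$ that stores $\Theta(L^{D-2})$ qubits with distance $\Theta(L^{D-1})$. Below a fixed temperature its lifetime is $\exp\Theta(L^{D-2})$, with no upper limit on $L$. In three dimensions the lifetime is thus exponential in $L$, which is optimal.

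## I. Introduction

A self-correcting quantum memory keeps a quantum state intact in a thermal bath, with no intervention until the state is read out. The toric code [1] and its planar version [2] fail at this task, because their anyons wander at no cost in energy. Indeed, no local 2D stabilizer Hamiltonian has a growing energy barrier [3]. The 4D toric code succeeds, with a lifetime exponential in its linear size $L$ [4,5]. How long can a memory last in fewer dimensions, and with the open boundaries that any sample has?

One approach gives up locality [6]. Hutter, Wootton, Röthlisberger and Loss [7] studied a planar code with repulsion between anyons and anyon holes. They found a lifetime exponential in $L^2$, with half the exponent of the periodic case. However, their Hamiltonian couples every pair of stabilizers, one spin flip costs an energy of order $L^2$, and the perturbative derivation fails beyond some size $L^*$. Later proposals use bosonic fields [8], whose protection is sensitive to perturbations [9], or long-range loop interactions [10].

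The other approach keeps locality and works in $D\geq3$ dimensions. The number $k$ of stored qubits, the distance $d$ and the lifetime $\tau$ at fixed temperature then obey
$$
d=O(L^{D-1}),\qquad k\,d^{2/(D-1)}=O(L^D),\qquad \log\tau=O(L^{D-2}),\tag{1}
$$
see Refs. [3], [11] and [12, App. C], respectively. Layer codes attain the first two bounds but are not self-correcting [13,14]. Balasubramanian, Davydova and Lin [15] constructed the first self-correcting memory in three dimensions, with one stored qubit and $\log\tau$ at least a small power of $L$. Yuan [12] then reached, for every $\varepsilon>0$,
$$
k=\Omega\Big(\frac{L^{D-2}}{\log^{2+\varepsilon}L}\Big),\quad d=\Omega\Big(\frac{L^{D-1}}{\log^{1+\varepsilon+1/(D-2)}L}\Big),\quad \log\tau=\Omega\Big(\frac{L^{D-2}}{\log^{1+\varepsilon}L}\Big).
$$
Whether the logarithms can be removed is posed as an open question in Ref. [14]. We show that they can.

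**Theorem.** *Fix $D\ge3$. There is a constant $C$ and, for infinitely many $L$, a CSS stabilizer Hamiltonian $H=\Delta\sum_a n_a$ on the box $\{1,\dots,L\}^D$ with the following properties. Each site holds at most $C$ qubits and checks, and each check has diameter at most $C$. The code has*
$$
k\ge L^{D-2}/C,\qquad d\ge L^{D-1}/C .
$$
*If $\beta\Delta\ge C$, the thermally encoded state of all $k$ qubits is recovered after time $t$ with error*
$$
\epsilon(t)\le\gamma_{\max}\,t\,\exp\!\big(-\beta\Delta L^{D-2}/C\big).\tag{2}
$$

Here $n_a$ projects onto a violation of check $a$, and $\gamma_{\max}$ is the largest rate of a single-qubit bath process. The family saturates all three bounds in Eq. (1).

In three dimensions our exponent is $L$ rather than the $L^2$ of Ref. [7], and Eq. (1) shows that bounded local terms allow no more. If a spin flip may cost an energy of order $L^2$, as it does there, Eq. (2) gives the exponent $L^3$. In four dimensions we obtain $L^2$ with bounded local terms.

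Like Refs. [12,15], we raise the energy of the two kinds of anyons alternately on a sequence of length scales, and like Ref. [12] we start from a layer code. In those works each scale costs a constant factor in size, which is the origin of the logarithms. We avoid this cost in two ways. First, many planar codes share a few ancillary ones, so that the overhead is summable over all scales. This gives only weak protection, but enough to bound the entropy of an anyon cluster by a constant times its energy. Second, we use this entropy bound to show that random parity checks on the two largest scales give each anyon an energy proportional to the full thickness of the stack.

Several ingredients have precedents. Our couplings are a spatial form of coherent parity checks [16]. Code rates that tend to one along a hierarchy appear in Ref. [17]. The use of randomness to beat the product bound for concatenated codes goes back to Thommesen [18], and multiscale clusters are in the spirit of Ref. [19].

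The paper is organized as follows. Section II introduces stacks, their error correction and the bath. Section III builds the hierarchy of parity checks, and Sec. IV combines it with a layer code and proves the theorem. The appendices contain the geometric and combinatorial details. Constants in $O(\cdot)$ never depend on $L$, on $\beta$ or on the level of the hierarchy.

## II. Error correction in stacks of planar codes

### A. Stacks of planar codes

Consider a square grid made of relatively open vertices, edges and faces. We write $c<c'$ if the cell $c$ lies in the boundary of $c'$. The *neighborhood* of a vertex consists of the vertex and the eight cells it bounds. The *class* of a vertex, a number in $\{0,1,2,3\}$, records the parities of its coordinates.

A *stack* $F$ has a finite set of *sheets* and is specified by the following data.

1. At each cell $c$, some of the sheets are *present*. They form the basis of a binary vector space $F(c)$.
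2. At each cell, all sheets are partitioned into *blocks*. Blocks at faces are single sheets. If $c<c'$, the blocks at $c'$ refine those at $c$.
3. For $c<c'$ there is a matrix $F_{c'c}:F(c)\to F(c')$, block diagonal for the blocks at $c$, with $F_{c''c'}F_{c'c}=F_{c''c}$.

Items 1 and 2 form the *layout*. Apart from the blocks, a stack is a cellular sheaf [20]. It defines a complex
$$
\bigoplus_{\text{vertices}}F(c)\xrightarrow{\ \delta\ }\bigoplus_{\text{edges}}F(c)\xrightarrow{\ \delta\ }\bigoplus_{\text{faces}}F(c),
$$
where $\delta$ sums the matrices $F_{c'c}$. We have $\delta^2=0$, since two edges lie between a face and each of its corners. The three bases label star operators, qubits and plaquette operators. The logical $X$ operators form the middle cohomology group $H^1$.

A single sheet present on $[0,L]\times(0,L)$ is the planar code. A sheet on an open square stores no qubit, and the product of its plaquette operators is the identity. On a closed square the same holds for the star operators. These redundancies will provide the protection.

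We use four operations on stacks. In a *subdivision*, each small cell inherits the data of the cell containing it, which does not change the cohomology. The *restriction* $F_U$ to an open or closed square $U$ sets all spaces outside $U$ to zero. Direct sums and tensor products are taken cell by cell. An *isomorphism* is a family of invertible maps $g(c)$ that intertwine the matrices. It need not preserve blocks or Hamming weights.

### B. Error correction

A pattern $e$ of $\sigma_x$ errors has the plaquette syndrome $\delta e$, and a pattern of $\sigma_z$ errors has the star syndrome $\delta^Te$. We treat these two *sectors* separately and write $\delta e$ for the syndrome in either. We identify binary vectors with their supports. A set of checks is *valid* if it is the syndrome of some error.

At read-out, the syndrome $\sigma$ is measured and a Pauli correction $E(\sigma)$ with that syndrome is applied. We call this map $\Phi_{\rm corr}$. A single-qubit error $e$ is *harmless* at $\sigma$ if
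$$
E(\sigma)+e+E(\sigma+\delta e)
$$
is a stabilizer, and *harmful* otherwise.

### C. Error model

We use the Davies weak-coupling limit [21], with the bath coupled to all single-qubit Pauli operators. The rates obey $\gamma(-\omega)=e^{-\beta\omega}\gamma(\omega)$, and $\gamma_{\max}$ is their maximum over the finitely many frequencies that occur. Let $\Phi^t_{\rm err}$ be the resulting evolution, and let $\mu(\sigma)\propto e^{-\beta\Delta|\sigma|}$ be the Gibbs distribution on valid syndromes.

As in Refs. [5,12,15,22], a code state $\rho_0$ is encoded thermally, as $\rho_\beta=\sum_\sigma\mu(\sigma)E(\sigma)\rho_0E(\sigma)^\dagger$. We define
$$
\epsilon(t)=\max_{\rho_0}\big\|\rho_0-\Phi_{\rm corr}\circ\Phi_{\rm err}^t(\rho_\beta)\big\|_1 .
$$
The lifetime $\tau$ is the time at which $\epsilon(t)$ first reaches a fixed small value.

For any Pauli operator $E$, the state $E\rho_0E^\dagger$ has a definite syndrome. The Davies generator therefore acts on such states as a classical jump process, which multiplies $E$ by single-qubit Pauli operators. The syndrome remains distributed as $\mu$. If no harmful jump occurs, the read-out succeeds. Bounding the probability of a harmful jump by the expected number of them gives the criterion of Refs. [5,22],
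$$
\epsilon(t)\le 6N\gamma_{\max}\,t\,p_{\rm harm}.\tag{3}
$$
Here $N$ is the total number of qubits and checks, and $p_{\rm harm}$ is the largest $\mu$-probability that a given single-qubit error is harmful.

We also need the Peierls inequality. If $A$ is valid, removing it from a syndrome is injective and lowers the energy by $\Delta|A|$. Hence
$$
\mu(\sigma\supseteq A)\le e^{-\beta\Delta|A|}.\tag{4}
$$

## III. Parity checks between sheets

### A. Attaching registers

A stack is *thin* if its blocks have at most four sheets at vertices and at most two at edges. A *ranking* numbers its $\nu$ sheets from $1$ to $\nu$ at each vertex. We require that ranks differ by at most 60 within a block, and that the rank of a sheet changes by at most 60 along an edge. The rank will serve as a third coordinate.

We now describe a *step*, which comes in a plaquette kind and a star kind. Its input is a thin ranked stack $F$ on the whole plane, a window size $W\le\nu$, and a binary $r\times W$ matrix $M$ with $r\le W$. The rows of $M$ are divided into equal *groups*. Lengths in this subsection are in units of the grid spacing of $F$.

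*Types.* Write the lowest rank in a block at the vertex $v$ as $(z-1)W+i$ with $1\le i\le W$. We call $z$ the window of the block and $i$ its index. Its *type* is the restriction of $F$ to this block and to the neighborhood of $v$, with the sheets numbered by rank. There are at most $n_0$ types, where $n_0$ is an absolute constant. Some steps will use random matrices, so we let $\mathcal T_v$ be the set of types that occur at $v$ for at least one value of these matrices.

*Registers.* Let $U_v$ be the square of side $7/4$ centered at $v$. It is open in a plaquette step and closed in a star step. For each vertex $v$, window $z$, row $a$ and type $T\in\mathcal T_v$, we add a *register*, which is a copy of $T_{U_v}$. Vertices of one class have disjoint squares, so their registers can use the same sheets. It is thus enough to add $\theta W$ sheets per window, where
$$
\theta=16n_0r/W .
$$
Let $\mathcal R$ be the direct sum of the registers, and put $F^0=F\oplus\mathcal R$.

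*Tiles.* Divide $[0,1/4)$ into equal half-open intervals, one for each group of rows. Give each quadruple (class, $a$, $i$, $T$) its own shift $s$ in the interval of the group of $a$. The *tile* of $\lambda=(v,z,a,i,T)$ is the closed unit square centered at $v+(s,s)$. Its boundary is a *loop*, and $\chi_\lambda$ is its indicator function. We subdivide by a factor $\Theta(rW)$, so that all tiles, squares $U_v$ and intervals end on grid lines. We keep each shift at least three new spacings from the ends of its interval.

The *corridor* of the group with interval $I$ is the set of points with a coordinate in $\frac12+I$ modulo 1. A cell meets at most two corridors. Outside a corridor, all tiles of its group at a given $v$ coincide, and as $v$ varies they partition the complement of the corridor.

*Coupling.* If the block $(z,i)$ at $v$ exists and has type $T$, let $N_\lambda$ copy it identically onto the register $(v,z,a,T)$. Otherwise let $N_\lambda=0$. In a plaquette step we define
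$$
g(c)=1+\sum_\lambda M_{ai}\,\chi_\lambda(c)\,N_\lambda,\qquad F'_{c'c}=g(c')\,F^0_{c'c}\,g(c).\tag{5}
$$
In a star step we replace $N_\lambda$ by $N_\lambda^T$, here and in Eq. (6). The product of any two maps $N_\lambda$ vanishes, so $g(c)^2=1$ and $F'$ is isomorphic to $F^0$. Since $N_\lambda$ commutes with $F^0$ inside $U_v$,
$$
F'_{c'c}=F^0_{c'c}+\sum_\lambda M_{ai}\,[\chi_\lambda(c)+\chi_\lambda(c')]\,N_\lambda F^0_{c'c}.\tag{6}
$$
Sheets are therefore coupled only on loops. At each cell on the loop of $\lambda$, we merge the sub-blocks of the block $(z,i)$ with their counterparts in the register. We do so whenever the block has the same layout as $T$, whether or not the coupling is switched on.

The new stack has three properties.

**(a) It is thin.** Loops avoid the old vertices, and different loops lie on different lines unless they differ only in $z$ or belong to distant vertices of one class. A loop inside an old face pairs up single sheets. Where it crosses an old edge, it pairs up blocks of at most two sheets. Two different loops can cross only inside an old face. If they use the same registers there, they have different indices, so each old sheet has at most one partner. Otherwise each register sheet has at most one partner. In both cases the blocks at the crossing have at most three sheets.

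**(b) It depends locally on the matrices.** Its layout does not depend on the values of any random matrices. By Eq. (6), $F'_{c'c}$ depends on $M$ only through rows that have a loop through $c$. Both $F'_{c'c}$ and $g(c)$ depend on $F$ only through the types at vertices within distance 1 of $c$.

**(c) It can be ranked.** Give an old sheet the provisional value $h$ equal to its rank at the nearest old vertex. Give a register sheet of window $z$ the value $h=zW$. Appendix A shows that, after a further subdivision by $O(W^2)$, there is a ranking that depends only on the layout and these values, with
$$
\text{rank}=(1+\theta)h+O(W).\tag{7}
$$

Altogether, a step subdivides the grid by a factor between $W$ and $O(W^4)$. It multiplies the number of sheets by at most $1+2\theta$.

### B. A hierarchy of constant overhead

Fix a large constant $w_1$ and an integer $J\ge2$, and put
$$
w_j=w_1^{4^{j-1}},\qquad W_j=w_j^4\quad(1\le j\le J),\qquad W_0=w_1,\qquad m=W_J .
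$$
Let $F_{J+2}$ consist of $m$ uncoupled sheets present on the whole plane. For $j=J+2,J+1,\dots,1$, step $j$ turns $F_j$ into $F_{j-1}$. It is a plaquette step for odd $j$ and a star step for even $j$.

In the two *top steps*, $j=J+2$ and $j=J+1$, the window size $W_j$ is the number of sheets of $F_j$. The matrix has $m$ rows, each forming its own group, and independent uniformly random entries. We put $w_j=\lfloor\eta_1m\rfloor$, where the constant $\eta_1>0$ is fixed in Sec. IV B. For these steps $\theta_j\le16n_0$.

In a *lower step*, $j\le J$, there are $2w_j+1$ identical groups. Each is a fixed matrix $M^{(j)}$ such that
$$
|q|+|M^{(j)}q|>C_1w_j^2\qquad\text{for all }q\ne0,\tag{8}
$$
where $C_1$ is an absolute constant fixed in Sec. IV B. Such a matrix exists with $O(w_j^2\log w_j)$ rows. Indeed, at most $(2W_j+1)^{C_1w_j^2}$ pairs $(q,\alpha)$ have total weight at most $C_1w_j^2$. A random matrix with $s$ rows maps a given $q\neq 0$ to a given $\alpha$ with probability $2^{-s}$.

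It follows that $\theta_j=O(w_j^{-1}\log w_j)$, which is at most $2^{-j}$ once $w_1$ is large. The final stack $F_0$ therefore has only
$$
\nu=O(m)
$$
sheets, however many steps there are.

From now on we subdivide everything to the grid of $F_0$ and use its spacing as the unit of length. Let $\ell_j$ be the spacing of the original grid of $F_j$. For large $w_1$,
$$
W_j\le\ell_j\le W_j^7\quad(1\le j\le J),\qquad W_j\le\ell_j\le m^{16}\quad(j>J).
$$
Undoing the maps $g$ of steps $1,\dots,j$ gives an isomorphism
$$
F_0\cong F_j\oplus\mathcal R_j\oplus\dots\oplus\mathcal R_1 .\tag{9}
$$

This isomorphism acts within each cell, and it is local in the vertical direction as well. To see this, let $\Theta_j=\prod_{i\le j}(1+\theta_i)$, which is bounded by an absolute constant. Define the *height* of a sheet of $F_j$ as $\Theta_j$ times its rank at the nearest vertex. Define the height of a register of step $j$ as $\Theta_jzW_j$. By Eq. (7), passing from $F_j\oplus\mathcal R_j$ to $F_{j-1}$ changes heights by $O(W_j)$. The map $g$ of step $j$ only mixes sheets whose heights differ by $O(W_j)$. Since $\sum_{i\le j}W_i=O(W_j)$, we obtain:

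**(d)** A basis vector of $F_0$ at height $h$ contributes only to those sheets of $F_j$ and $\mathcal R_j$ whose height is $h+O(W_j)$. In particular, it contributes to $O(W_j)$ sheets of $F_j$. The same holds for the inverse transpose of the isomorphism, which acts on the star sector.

## IV. The layer code as a quantum memory

### A. From the layer code to the memory Hamiltonian

Our input is a good quantum locally testable code. We use the following theorem of Gay and Jeronimo [23]; see also Ref. [24].

*For infinitely many $n$ there is a CSS code on $n$ qubits, with $O(n)$ checks and a Tanner graph of bounded degree, that has $\Omega(n)$ logical qubits and distance $\Omega(n)$. In both sectors, every valid syndrome $\sigma$ is produced by an error of weight $O(|\sigma|)$.*

Appendix B writes the layer code [13] of this input as a stack $K$. It lives on a square with $O(1)$ grid cells, and its blocks have bounded size. It has one sheet for each qubit and each check of the input, and we call these the *labels*.

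Let $n$ be large, and choose the largest $J$ with $m^{20}\le n^{1/(D-2)}$. Then $m=n^{\Omega(1)}$. Give the grid of $K$ a spacing
$$
\Lambda=\Theta\big((nm)^{1/(D-2)}\big),\qquad \Lambda\ge m^{20},
$$
that is a multiple of $\ell_{J+2}$. Our memory is the code of the stack $K\otimes F_0$, with an energy $\Delta$ for each violated check.

To measure distances, we introduce *sites* $(\kappa,p,h)$. Here $\kappa$ is a label, $p$ is a vertex of the fine grid in the square, and $1\le h\le\nu$. Two sites are adjacent if they differ by one step in $p$, by one step in $h$, or by a change of $\kappa$ within a block of $K$ at $p$. A qubit or check with label $\kappa$, sheet $s$ and cell $c$ is placed at the lower left corner of $c$, with $h$ the rank of $s$ there. By the definition of a ranking, all checks have bounded diameter in this graph.

A ball of radius $R<\Lambda/2$ stays within the neighborhood of one vertex of the grid of $K$. Its labels thus lie in one block, so it contains $O(1)$ labels and $O(R^3)$ checks.

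Appendix C maps the sites into a $D$-dimensional box of side $L=\Theta(\Lambda)$, with bounded density and bounded stretching of distances. This gives the locality claimed in the theorem, and
$$
nm=\Theta(L^{D-2}).
$$

Appendix B shows that $K\otimes\mathcal R_j$ stores no qubit for any $j$. Projecting Eq. (9) onto $K\otimes F_{J+2}=K^{\oplus m}$ and then passing from $K$ to the input code gives a linear map $\Pi$ in each sector, with the following properties.

- It sends errors and syndromes of the memory to those of $m$ copies of the input code, and commutes with $\delta$.
- It maps stabilizers to stabilizers and is a bijection on logical classes.
- It moves each label by at most two steps in the Tanner graph.

In particular, $k=\Omega(nm)=\Omega(L^{D-2})$.

### B. Confinement of anyons

Fix a sector, and call the steps of the corresponding kind *matching*. Put $R_j=C_2\ell_j$ for a large constant $C_2$. The *$R$-components* of a set of checks are obtained by joining checks at distance at most $R$.

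We call a set $S$ *bound* if, for every matching step $j$, each $R_j$-component of $S$ either has more than $w_j$ elements or is all of $S$. We call it *weakly bound* if this holds for the matching lower steps. Appendix D shows that
$$
\#\{\text{weakly bound sets of size }w\}\le Ne^{C_3w},\tag{10}
$$
where $C_3$ does not depend on $L$ or $\eta_1$. This is the entropy bound announced in the introduction. The energy bound is the following.

**Lemma.** *The matrices of the top steps can be chosen such that, in both sectors, every minimal nonempty valid syndrome is bound.*

*Proof.* Eq. (9), tensored with $K$, sends a set $A$ of checks to an image $A_j$ in $K\otimes F_j$ and to images in the registers of steps $1,\dots,j$. The set $A$ is valid if and only if all these images are.

*Isolation.* Let $A$ be an $R_j$-component of a valid syndrome $\sigma$. A register $K\otimes T_{U_v}$ of any step $i\le j$ splits into direct summands according to the blocks of $K$ at $v$. By (d), all checks that contribute to one summand lie within distance $O(\ell_i)\le R_j$ of each other. The image of $A$ in that summand is thus either zero or the image of $\sigma$. Hence $A$ has valid images in all registers of steps $i\le j$, and it remains to study $A_j$.

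*The parity constraint.* Let $j$ be a matching step, and let $A$ be any set of checks. In this sector the change of basis of step $j$ has the form (5), with $N_\lambda$ rather than its transpose. So $A_{j-1}$ consists of $A_j$ on the old sheets and a second part on the register sheets.

Call a group of rows *free* if $A$ avoids its corridor. Fix a free group, together with $v$, $z$ and $T$. Let $\mathcal H$ be the space of all sets of checks of $K\otimes T_{U_v}$, modulo the valid ones. Let $q_i\in\mathcal H$ be the class of the part of $A_j$ that lies in the block $(z,i)$ and in the group's tile at $v$. We put $q_i=0$ unless this block has type $T$. Let $\alpha_a\in\mathcal H$ be the class of the part of $A_{j-1}$ on the register $(v,z,a,T)$. By Eq. (5), the image of $A$ in this register is valid exactly when
$$
\sum_iM_{ai}\,q_i=\alpha_a .\tag{11}
$$

If all $q_i$ vanish for one free group and all $v,z,T$, then $A_j$ is valid. Indeed, the tiles and blocks partition $A_j$, and each part is the syndrome of an error in a copy of $K\otimes T_{U_v}$. That error has the same syndrome in $K\otimes F_j$. This is because $U_v$ is open in the plaquette sector and closed in the star sector, so no check outside $U_v$ is affected.

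*Lower steps.* Let $j\le J$ be matching, and let $A$ be an $R_j$-component of a valid syndrome with $|A|\le w_j$. At least one of the $2w_j+1$ groups is free, and Eq. (11) holds by isolation. By (d), $A_{j-1}$ involves at most $|A|\cdot O(W_{j-1})\le C_1w_j^2$ sheets of $F_{j-1}$. This inequality fixes $C_1$. So at most $C_1w_j^2$ of the $q_i$ and $\alpha_a$ are nonzero.

Apply any linear functional on $\mathcal H$ to Eq. (11). By Eq. (8), it must vanish on every $q_i$. Hence all $q_i$ are zero, and $A$ is valid. If the syndrome is minimal, $A$ is all of it. Minimal valid syndromes are therefore weakly bound, for all values of the random matrices.

*Top steps.* Let $j$ be the matching top step. Since the layout is fixed, we can fix a set $A$ of $w$ checks before drawing the matrices. Say that $A$ *escapes* if its images in all registers of step $j$ are valid but $A_j$ is not.

At least $m-2w$ rows are free. Condition on all random entries outside these rows. This determines $F_j$, and we claim that it also determines $A_{j-1}$. By (b), the maps $g$ of the steps $i<j$ at a cell of $A$ depend on the matrix of step $j$ only through types of $F_{j-1}$ within distance $\ell_1+\dots+\ell_{j-1}\le2\ell_{j-1}$. The loops of the free rows are at least $3\ell_{j-1}$ away, which proves the claim.

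All $q_i$ and $\alpha_a$ are thus fixed. If $A_j$ is not valid, then for each free row there are $v,z,T$ for which some $q_i$ is nonzero. The corresponding Eq. (11) holds with probability at most $1/2$, independently for different rows. So $A$ escapes with probability at most $2^{-(m-2w)}$.

By Eq. (10), the probability that some weakly bound set of size at most $w_j$ escapes is at most
$$
\sum_{w\le\eta_1m}Ne^{C_3w}\,2^{-(m-2w)} .
$$
Since $\log N=O(\log m)$, this is below $1/2$ for a small constant $\eta_1$ and all large $n$. We fix matrices for which no such set escapes in either sector.

Finally, let $A$ be an $R_j$-component of a minimal valid syndrome $\sigma$, with $|A|\le w_j$. Its components at smaller scales are components of $\sigma$, so $A$ is weakly bound. Its register images are valid by isolation, and it does not escape. Hence $A$ is valid, and $A=\sigma$. ∎

We draw two consequences.

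*Clusters.* The union of two intersecting bound sets is bound. Indeed, an $R_j$-component of the union with at most $w_j$ elements contains a component of one of the two sets. It then contains that whole set, so it meets the other set and contains it too. Single checks are bound, so every set $S$ is partitioned by its maximal bound subsets, which we call its *clusters*.

A valid syndrome is a disjoint union of minimal ones. The lemma therefore gives
$$
\sigma\subseteq S\text{ valid},\quad S_0\text{ a cluster of }S\quad\Longrightarrow\quad\sigma\cap S_0\text{ valid}.\tag{12}
$$

*Labels.* A bound set $S$ carries $O(1+|S|/m)$ labels. To see this, let $j$ be the matching top step and put $R=w_jR_j$, so that $2R<\Lambda/2$. The ball of radius $R$ around any element of $S$ contains all of $S$ or more than $w_j$ of its elements. A maximal subset of $S$ with mutual distances above $2R$ thus has at most $1+|S|/w_j$ elements. The balls of radius $2R$ around them cover $S$, and each contains $O(1)$ labels.

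### C. Lifetime at finite temperature

For a valid $A$, let $f(A)$ be an error with syndrome $\Pi A$ that has minimal weight in each of the $m$ copies of the input code. We write $\equiv$ for equality up to stabilizers of these copies.

Call a set of checks or qubits *sparse* if it carries at most $\eta_2n$ labels. Choose the constant $\eta_2$ so small that the following holds. For any valid subset $A$ of a sparse set and any sparse error $e$, the errors $f(A)$, $f(\delta e)$ and $\Pi e$ have, in each copy, weight below a third of the input distance. This is possible by local testability and the locality of $\Pi$. An error with no syndrome and weight below the distance is a stabilizer. Hence, for valid subsets $A,B$ of one sparse set and for a sparse error $e$,
$$
f(A+B)\equiv f(A)+f(B),\qquad f(\delta e)\equiv\Pi e .\tag{13}
$$
By the label count of Sec. IV B, there is a number
$$
w_*=\Omega(nm)=\Omega(L^{D-2})
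$$
such that every bound set with fewer than $w_*$ elements is sparse.

We can now define the decoder. The clusters of a valid syndrome $\sigma$ are valid by Eq. (12). Let $E(\sigma)$ be an error with syndrome $\sigma$ such that
$$
\Pi E(\sigma)\equiv\sum_{A\text{ cluster of }\sigma}f(A).
$$
It exists and is unique up to stabilizers, because $\Pi$ is a bijection on logical classes.

Consider a single-qubit error $e$ and put $\sigma'=\sigma+\delta e$. If $\delta e=0$, then $e$ is harmless by Eq. (13). Otherwise $\delta e$ has diameter at most $R_1$, so it is bound and lies in one cluster $S_0$ of $\sigma\cup\delta e$. The other clusters of $\sigma\cup\delta e$ are clusters of both $\sigma$ and $\sigma'$. The remaining clusters of $\sigma$ and $\sigma'$ partition $\sigma\cap S_0$ and $\sigma'\cap S_0$, respectively. If $|S_0|<w_*$, Eq. (13) gives
$$
\Pi\big[E(\sigma)+E(\sigma')\big]\equiv f(\sigma\cap S_0)+f(\sigma'\cap S_0)\equiv f(\delta e)\equiv\Pi e,
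$$
so $e$ is harmless.

A harmful error thus requires a bound set $S_0$ of size $w\ge w_*$ whose intersection with $\sigma$ is valid and contains $S_0\setminus\delta e$. Let $C_4$ bound $|\delta e|$. For a given $S_0$ there are at most $2^{C_4}$ such intersections. Eqs. (4) and (10), summed over both sectors, give
$$
p_{\rm harm}\le2\sum_{w\ge w_*}Ne^{C_3w}\,2^{C_4}\,e^{-\beta\Delta(w-C_4)}\le Ne^{-\beta\Delta w_*/2}
$$
once $\beta\Delta$ exceeds a constant. We insert this into Eq. (3). Since $N$ is polynomial in $L$, we obtain Eq. (2).

### D. The code distance

Let $e$ be an error with $\delta e=0$. Cut the square along all lines on which a coordinate equals $o$ modulo $\Lambda$, where $\Lambda/4\le o\le3\Lambda/4$. Each resulting region surrounds one vertex of the grid of $K$. Split $e=\sum_be_b$ according to the region and to the block of $K$ at its vertex.

Away from the cuts, all qubits of a check belong to one region and one block. So $\delta e_b$ is supported within distance $O(1)$ of the cuts. Averaging over $o$, we find a value for which $S=\bigcup_b\delta e_b$ has $O(|e|/\Lambda)$ elements.

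Suppose that $|S|<w_*$. Then every cluster $S_0$ of $S$ is sparse. The sets $e_b$ and $\delta e_b$ are also sparse, since they carry $O(1)$ labels. Eqs. (12) and (13) give
$$
\Pi e\equiv\sum_bf(\delta e_b)\equiv\sum_{S_0}\sum_bf(\delta e_b\cap S_0)\equiv\sum_{S_0}f(\delta e\cap S_0)=0 ,
$$
so $e$ is a stabilizer. Hence $d=\Omega(\Lambda w_*)=\Omega(L^{D-1})$. This completes the proof of the theorem.

## V. Conclusions

A local stabilizer Hamiltonian with open boundaries can attain the geometric limits on log-lifetime, capacity and distance at once, up to constant factors. In three dimensions it stores $\Theta(L)$ qubits with distance $\Theta(L^2)$ for a time $e^{\Theta(L)}$. The entropy of anyons, which destroys the ordinary layer code, need not cost even a logarithm.

Boundaries are essential to the construction. Each register is a small patch whose boundary creates a redundancy among its checks. These redundancies penalize isolated anyons, and sharing them among many sheets keeps their total volume proportional to that of the code.

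The result is asymptotic. Our constants are large, the top matrices and the placement of the qubits are obtained probabilistically, and we make no claim about the running time of the decoder. We assume the standard thermal encoding, rather than the ground-state initialization of Ref. [7]. We have not studied perturbations of the Hamiltonian.

## Appendix A: Ranking the sheets

We prove property (c), working on the grid on which the loops were drawn. The provisional values $h$ differ by $O(W)$ within a block and along an edge. For $0\le x\le\nu+W$, the number of sheets with $h\le x$ is $(1+\theta)x+O(W)$. Sorting by $h$ at each vertex thus gives preliminary ranks that obey Eq. (7).

For a block $b$ at a vertex $u$, let $x(b)$ be its lowest preliminary rank, and put $y(b)=4x(b)+\mathrm{class}(u)$. There is an integer $B=O(W)$ such that, for any sheet and face, the values $y$ of its blocks at the four corners differ by at most $B$.

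Give $b$ the color $i\in\{0,\dots,B-1\}$ equal to $x(b)$ modulo $B$. Let $\varphi_b$ be a function of the maximum-norm distance from $u$. It equals 1 up to distance $\frac12+\frac i{2B}$, equals 0 from distance $\frac12+\frac{i+1}{2B}$ on, and is linear in between.

Let $b_1,\dots,b_4$ be the blocks of a sheet $s$ at the corners of a face, ordered by class. For a point $p$ of the closed face we put
$$
y(s,p)=\sum_{i=1}^4y(b_i)\,\varphi_{b_i}(p)\prod_{i'<i}\big(1-\varphi_{b_{i'}}(p)\big).
$$
This is a convex combination, since one of the four functions equals 1 at $p$. On an edge it depends only on the blocks at the two endpoints, and at a vertex only on the block there. So it is continuous in $p$, and sheets in a common block at $p$ have equal values. Its slope is $O(B^2)$. We subdivide by $O(B^2)$, so that it changes by at most $1/2$ along each new edge.

At a given $p$, at most 20 sheets have their value in any half-open unit interval. There are two cases.

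- If all four functions of a sheet equal 0 or 1, its value is an integer $y(b)$. This integer determines the corner and the block, which accounts for at most four sheets.
- At each corner, only one color can have $0<\varphi<1$. Sheets in different blocks of that color have values at least $4B-2B>1$ apart. This accounts for at most four sheets per corner.

We now rank the sheets by $y(s,p)$ at each new vertex. Ranks within a block differ by less than 20. A sheet can exchange order along an edge only with sheets whose value is within 1 of its own, so its rank changes by at most 60. Finally, $y(s,p)/4$ is within $O(W)$ of the preliminary rank at a nearest corner. The new rank is therefore also within $O(W)$ of it, which gives Eq. (7).

## Appendix B: The layer code as a stack

*Definition.* Write the input code as $\mathcal X\xrightarrow{\delta_X}\mathcal Q\xrightarrow{\delta_Z}\mathcal Z$, where the spaces are spanned by its $X$ checks, qubits and $Z$ checks. Color the checks with colors $1,\dots,\zeta$, where $\zeta=O(1)$, so that checks of the same kind and color are more than four steps apart in the Tanner graph.

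On the unit grid, the sheets of $\mathcal X$ are present on $[0,\zeta+1]^2$, those of $\mathcal Q$ on $[0,\zeta+1]\times(0,\zeta+1)$, and those of $\mathcal Z$ on $(0,\zeta+1)^2$. Let $P(c)$ project onto the $X$ checks of the colors $s$ for which $y>s$ on $c$. Let $P'(c)$ project onto the $Z$ checks of the colors $s$ for which $x>s$ on $c$. For cells in the closed square we put
$$
G(c)=1+\delta_XP(c)+P'(c)\delta_Z,\qquad K_{c'c}=G(c')G(c)\big|_{K(c)} .
$$
Since $\delta_Z\delta_X=0$, we have $G(c)^2=1$ and
$$
G(c')G(c)=1+\delta_X\big[P(c)+P(c')\big]+\big[P'(c)+P'(c')\big]\delta_Z .
$$
The second term acts only across the lines $y=s$, where $\mathcal Q$ is present. The third acts only across the lines $x=s$, and only where $\mathcal Q$ is present, and there $\mathcal Z$ is present too. So $K$ is a stack.

On the line $y=s$, each $X$ check of color $s$ forms a block with its qubits. The same holds for the $Z$ checks on the line $x=s$. At crossings we merge overlapping blocks. By the coloring, a block contains at most one check of each kind, so its size is bounded.

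*Relation to the input code.* On any subdivision, write $\delta=\delta_0+\delta_1$, where $\delta_0$ belongs to the uncoupled sheets. A sheet of $\mathcal X$, $\mathcal Q$ or $\mathcal Z$ has one-dimensional cohomology, in degree 0, 1 or 2 respectively. It is generated by all vertices, by a row of vertical edges, or by one face. Choose a strong deformation retraction $(\pi_0,\iota_0,\psi)$ onto this cohomology, sheet by sheet.

The term $\delta_1$ follows the Tanner graph from $\mathcal X$ to $\mathcal Q$ to $\mathcal Z$, so $(\delta_1\psi)^3=0$. The homological perturbation lemma [25] states that
$$
\pi=\pi_0\big[1+\delta_1\psi+(\delta_1\psi)^2\big],\qquad\iota=\big[1+\psi\delta_1+(\psi\delta_1)^2\big]\iota_0
$$
are then mutually inverse homotopy equivalences between $K$ and $\mathcal X\oplus\mathcal Q\oplus\mathcal Z$, with differential $\pi\delta_1\iota_0$. This lemma is used similarly in Refs. [12,15].

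Terms from $\mathcal X$ to $\mathcal Z$ vanish by degree, so the differential is $\pi_0\delta_1\iota_0$. The map $\delta_1$ sends the generator of an $X$ check to a row of edges in the sheet of each of its qubits. It sends such a row to one face in the sheet of each adjacent $Z$ check. We thus recover $\delta_X$ and $\delta_Z$. Both $\pi$ and $\iota$ move labels by at most two steps. To define $\Pi$ we use $\pi$ in the plaquette sector and $\iota^T$ in the star sector.

*The registers store no qubits.* Call a stack *regular* if, at every vertex of every subdivision, the complex of the neighborhood has cohomology only in degree 2. This property is local. It is preserved by isomorphisms, direct sums and direct summands.

Near a vertex $p$, the maps $G(c)G(p)$ turn $K$ into a sum of uncoupled sheets. For one sheet, the complex of the neighborhood is a tensor product of two one-dimensional complexes. Each nonzero factor is a vertex with two edges, a single edge, or a vertex with one edge. The first two have cohomology only in degree 1, and the third has none. So $K$ is regular, and hence so is $K\otimes F_{J+2}$.

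Suppose that $K\otimes F_j$ is regular for all values of the random matrices. Then $Y=K\otimes T$ is regular on the neighborhood of $v$ for each $T\in\mathcal T_v$, being a direct summand for some of these values. The stack $Y$ is constant across each side of $U_v$. At a point on a side, restriction to $U_v$ therefore replaces a factor "vertex with two edges" by "single edge" or "vertex with one edge". At a corner it replaces both factors. This either preserves the cohomology or removes it. So $Y_{U_v}$ is regular, and hence so is $K\otimes F_{j-1}$.

To compute $H^1(Y_{U_v})$, cut $U_v$ only along the two grid lines through $v$. If $U_v$ is open, we obtain the complex of the neighborhood of $v$, and $H^1=0$ by regularity. If it is closed, the cells on its sides map identically onto the adjacent inner cells. Canceling these pairs, first horizontally and then vertically, leaves only $Y(v)$ in degree 0. Again $H^1=0$.

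## Appendix C: Placing the qubits

We use a random embedding, as in Refs. [15,26]. Parallel planes let us avoid a logarithmic loss, as they do for layer codes [13,14].

Each block $b$ of $K$ at a vertex $u$ of its original grid receives $D$ independent coordinates. Each is $2\Lambda\,\mathrm{class}(u)$ plus a uniformly random element of $\{1,\dots,\Lambda\}$. For blocks at different corners of a face, every coordinate then differs by between $\Lambda$ and $7\Lambda$.

For each label $\kappa$ we define a map $\Psi_\kappa$ from the square to $\mathbb R^D$. Divide each face into $D\times D$ small squares, with vertices $(a,a')$ for $0\le a,a'\le D$. At $(a,a')$, take the $i$th coordinate from the block of $\kappa$ at one corner of the face. This corner is on the right exactly if $a\ge i$, and on the top exactly if $a'\ge i$.

On an off-diagonal small square, one coordinate changes horizontally and a different one vertically. We extend the map affinely there. On the $i$th diagonal square, only the $i$th coordinate changes. We send its center to the image of its lower left corner, displaced by $\Lambda$ along axis $i+1$ modulo $D$, and extend affinely to the four triangles.

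Each label thus has $O(1)$ pieces. Each piece is mapped, with bounded distortion, into a plane parallel to two coordinate axes. On an edge of the grid of $K$, the map depends only on the blocks at the endpoints, and at a vertex only on the block there. So it is continuous, and labels in a common block at $p$ have the same image. We place the site $(\kappa,p,h)$ at the lattice point nearest to
$$
\Psi_\kappa(p)+h\,(1,\dots,1).
$$
Adjacent sites land at bounded distance, in a box of side $O(\Lambda+\nu)=O(\Lambda)$. The vector $(1,\dots,1)$ is transverse to every coordinate plane, so one piece contributes $O(1)$ sites to each lattice point.

Consider two parallel pieces that have no corner block in common. They can reach the same lattice point only if their $D-2$ fixed coordinates all differ by the same integer, of modulus at most $\nu$. This event has probability at most $(2\nu+1)\Lambda^{-(D-2)}$. It shares random variables with $O(n)$ other such events.

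By the Lovász local lemma [27], events of probability at most $p$ can all be avoided if each depends on at most $1/(ep)-1$ others. This applies once $\Lambda^{D-2}$ is a large constant multiple of $n\nu=O(nm)$. Parallel pieces that reach one lattice point then pairwise share a corner block. Each block belongs to $O(1)$ pieces, so the density is bounded.

## Appendix D: Counting bound sets

We prove Eq. (10). Let $j_1<\dots<j_s$ be the matching lower steps, and let $S$ be weakly bound with $|S|=w$. The number of its $R_{j_i}$-components, minus one, is at most $w/w_{j_i}$. Joining components scale by scale gives a spanning tree of $S$ whose edges have $s+1$ kinds:

- at most $w$ edges of kind 1, of length at most $R_{j_1}$;
- at most $w/w_{j_{i-1}}$ edges of kind $i$, of length at most $R_{j_i}$, for $2\le i\le s$;
- at most $w/w_{j_s}$ edges of kind $s+1$, of any length.

Given one end of an edge of kind $i$, there are at most $V_i$ choices for the other. Here $V_i=O(R_{j_i}^3)$ for $i\le s$, and $V_{s+1}=N$. We have $V_1=O(1)$. For $i\ge2$ we have $\log V_i=O(\log w_{j_{i-1}})$, because $w_{j+2}=w_j^{16}$ and $w_{j_s}\ge m^{1/16}=N^{\Omega(1)}$.

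Now generate a set at random. Choose a root check uniformly, and choose uniformly one of the at most $4^w$ rooted plane trees with $w$ vertices. Give each edge the kind $i$ with probability at least $2^{-i}$, and choose its far end uniformly among the allowed checks. This procedure produces $S$ with probability at least
$$
\frac{4^{-w}}N\exp\Big[-w\ln(2V_1)-w\sum_{i=2}^{s+1}\frac{\ln(2^iV_i)}{w_{j_{i-1}}}\Big]\ge\frac{e^{-C_3w}}N ,
$$
since the sum is bounded independently of $s$. The probabilities of different sets add up to at most one, which proves Eq. (10).
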